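\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\bH}{\bar H}
\newcommand{\bG}{\bar G}
\newcommand{\bW}{\bar W}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lip}{\mathrm{Lip}}

\title{The Exact Rate of Quantitative Affine Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $Y$ be an infinite dimensional Banach space with an equivalent uniformly convex norm, for example a UMD space. Let $r$ be the supremum of the numbers such that every $1$-Lipschitz map from the unit ball of $\ell_2^n$ to $Y$ is within $\e\rho$ of an affine map on some sub-ball of radius $\rho\ge r$. We prove that $r=\exp(-(1/\e)^{n+o(n)})$ for every fixed $\e\le10^{-10}$. The lower bound on $r$ holds for all $\e\le 1/2$, and it holds for every $n$-dimensional normed domain if $1/\e$ is replaced by $1+1/\e$.
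\end{abstract}

\section{Introduction}

We write $B_X$ for the unit ball of a normed space $X$, and $B^n$ and $|\cdot|$ for the unit ball and the norm of $\ell_2^n$. The notation $a\lesssim b$ means that $a/b$ is at most a universal constant.

Let $r_n(\e)$ be the supremum of those $r$ such that every $1$-Lipschitz $f:B^n\to\ell_2$ is uniformly within $\e\rho$ of an affine map on some sub-ball of radius $\rho\ge r$. Hyt\"onen, Li and Naor~\cite{HLN} showed that for small $\e$,
\begin{equation}\label{eq:known}
\exp(-\e^{-Cn})\le r_n(\e)\le \exp(-cn/\e^2).
\end{equation}
They asked for the true rate as $n\to\infty$, and for sharp bounds for other domains and targets~\cite[Question~6]{HLN}. A special case of our results is the identity
\begin{equation}\label{eq:limit}
\forall\,\e\in(0,10^{-10}],\qquad \lim_{n\to\infty}\Big(\log\frac1{r_n(\e)}\Big)^{1/n}=\frac1\e .
\end{equation}

\subsection{The modulus of affine approximability}

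\begin{definition}[\cite{BJLPS}]
For normed spaces $X,Y$, let $r^{X\to Y}(\e)$ be the supremum of those $r\ge0$ for which every Lipschitz $f:B_X\to Y$ admits a ball $x+\rho B_X\subseteq B_X$ with $\rho\ge r$ and an affine $\Lambda:X\to Y$ such that $\|f-\Lambda\|_Y\le\e\rho\|f\|_\Lip$ on this ball.
\end{definition}

If $\dim X<\infty$, this modulus is positive for all $\e$ exactly when $Y$ has an equivalent uniformly convex norm~\cite{BJLPS}. Our main result determines its rate of decay for all such infinite dimensional targets.

\begin{theorem}\label{thm:main}
There is a universal $c_0>0$ such that if $Y$ is infinite dimensional and has an equivalent uniformly convex norm, then for every fixed $\e\in(0,10^{-10}]$, as $n\to\infty$,
$$\log\log\frac1{r^{\ell_2^n\to Y}(\e)}=n\log\frac1\e+O(n^{1-c_0}).$$
\end{theorem}

Theorem~\ref{thm:main} is the conjunction of the next two theorems. The martingale cotype $q$ constant $\mathfrak m_q(Y)$ is the least $\mathfrak m$ such that $\sum_k\E\|M_{k+1}-M_k\|_Y^q\le \mathfrak m^q\sup_k\E\|M_k\|_Y^q$ for all $Y$-valued martingales. By Pisier~\cite{Pis}, it is finite for some $q\ge 2$ if $Y$ has an equivalent uniformly convex norm.

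\begin{theorem}\label{thm:lower}
Let $\dim X=n$, $q\ge2$ and $\e\in(0,1/2]$. Put $K=1/\e$ if $X$ is Euclidean and $K=1+1/\e$ otherwise. Then, for a universal constant $C$,
$$r^{X\to Y}(\e)\ge\exp\Big(-\big(Cn^3\mathfrak m_q(Y)/\e\big)^qK^n\Big).$$
\end{theorem}

\begin{theorem}\label{thm:upper}
There are universal $c_0,n_0>0$ such that if $n\ge n_0$ and $\exp(-n^{c_0})\le\e\le10^{-10}$, then every infinite dimensional Banach space $Y$ satisfies
$$r^{\ell_2^n\to Y}(\e)\le\exp\big(-\e^{-n}e^{-n^{1-c_0}}\big).$$
\end{theorem}

\begin{remark}
If $Y$ has UMD constant at most $\beta\ge2$, one can take $q\lesssim\beta$ and $\mathfrak m_q(Y)\lesssim\beta^2$; see the introduction of~\cite{HN}. Theorem~\ref{thm:lower} then gives $r^{X\to Y}(\e)\ge\exp(-(\beta n/\e)^{C\beta}K^n)$. So the factor $\e^{-cn}$ in~\cite[Theorem~2]{HLN} becomes $K^n$. By Theorem~\ref{thm:upper}, for small $\e$ this base is optimal for Euclidean domains, and optimal up to the additive $1$ among bounds valid for all domains.
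\end{remark}

\subsection{Previous work}

Bates, Johnson, Lindenstrauss, Preiss and Schechtman~\cite{BJLPS} introduced the modulus, and Li and Naor~\cite{LN} gave the first explicit lower bound for finite dimensional domains. The bound $\exp(-\e^{-c(Y)n})$ was proved in~\cite{HLN} for UMD targets, and by Hyt\"onen and Naor~\cite{HN} for all uniformly convex targets. Both proofs go through vector-valued forms of an $L_q$ inequality of Dorronsoro~\cite{Dor}. The passage from $L_q$ to $L_\infty$ in~\cite[Lemma~4]{HLN} gives the base $9/\e$. Theorem~\ref{thm:lower} uses the inequality of~\cite{HN} and changes only this passage. In the Euclidean case the change follows the geometry of Rogers' coverings of a ball by smaller balls~\cite{Rog}.

Most of this article is devoted to Theorem~\ref{thm:upper}. The upper bound in~\eqref{eq:known}, obtained in~\cite{HLN} with Fefferman, spends a new coordinate of the domain on every $O(\e^{-2})$ scales. We need to reuse directions exponentially often. Moreover, losing any constant factor in the Lipschitz constant would change the limit in~\eqref{eq:limit}. This rules out partitions of unity and direct sums over classes of scales.

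Several of our tools have precedents. Controlling a derivative pointwise by means of a divergence is in the spirit of examples of Preiss and Ti\v ser~\cite{PT} in Fr\'echet differentiability; see also~\cite{LPT}. The spirals below are those of Nash~\cite{Nash}, with one direction per scale as in the example of~\cite{HLN}. Keeping eigenvalues below a slowly moving barrier by means of a potential is an idea of Batson, Spielman and Srivastava~\cite{BSS}.

\subsection{Open questions}

\begin{question}[Larger $\e$]
Does~\eqref{eq:limit} hold for all $\e\le1/2$? Our construction needs $\e$ to be small. For the values $1/4$ and $1/2$ singled out in~\cite{HLN} and~\cite{LN}, we prove only that the upper limit is at most $4$ and $2$, respectively.
\end{question}

\begin{question}[Other domains]
Does Theorem~\ref{thm:lower} hold with $K=1/\e$ for every $X$? What is the rate for $X=\ell_1^n$?
\end{question}

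\section{Geometric preliminaries}

In this section $X,q,\e,K$ are as in Theorem~\ref{thm:lower}.

\begin{lemma}\label{lem:avg}
There is a universal $c>0$ with the following property. Suppose that $f:B_X\to Y$ is $1$-Lipschitz, $\Lambda$ is affine, and $\fint_{\frac12B_X}\|f-\Lambda\|_Y^q\le(c\e n^{-5/4})^qK^{-n}$. Then for some $R\in[1/3,1]$, $f$ is within $\e R$ of an affine map on $RB_X$.
\end{lemma}

\begin{proof}
Put $a=(1-\frac1{2n})\e$. We claim that there are $\lambda\in[1/2,3/2]$, $\mu\in\R$ and, for each $x\in B_X$, a random vector $Z_x\in\lambda B_X$ with three properties: $\E Z_x=\mu x$; $\E\|Z_x-x\|_X\le a$; and its density with respect to the uniform probability on $\lambda B_X$ is $\lesssim\sqrt nK^n$.

In general take $Z_x=x+\e U$ with $U$ uniform on $B_X$, and $\lambda=1+\e$; recall that $\E\|U\|_X=n/(n+1)$. In the Euclidean case put $b=\sqrt{1-a^2}$ and $Z_x=b(bx+aU)$, where $U$ is uniform on $\{u\in B^n:|\langle u,x\rangle|\le1/n\}$. This symmetric set has relative volume $\gtrsim1/\sqrt n$. We have $|Z_x|\le\lambda:=b\sqrt{1+1/n}$ and $\E|Z_x-x|^2\le a^4+a^2b^2=a^2$. The density is $\lesssim\sqrt n(\lambda/(ab))^n\lesssim\sqrt n\e^{-n}$.

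Let $R=1/(2\lambda)$. By H\"older's inequality, if $c$ is small then for every $x\in B_X$,
\[
\|f(Rx)-\Lambda(\mu Rx)\|_Y\le R\,\E\|Z_x-x\|_X+\E\|(f-\Lambda)(RZ_x)\|_Y\le aR+O(c\e/n)\le\e R.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

By~\cite[Theorem~5]{HN} and John's theorem, every compactly supported Lipschitz $h:X\to Y$ satisfies
$$\Big(\int_X\int_0^\infty\inf_{\Lambda\text{ affine}}\fint_{x+tB_X}\|h-\Lambda\|_Y^q\,\frac{dt\,dx}{t^{q+1}}\Big)^{1/q}\lesssim\sqrt n\,\mathfrak m_q(Y)\vol(\operatorname{supp}h)^{1/q}\|h\|_\Lip .$$
Let $f:B_X\to Y$ be $1$-Lipschitz with $f(0)=0$. Apply this inequality to the $5n$-Lipschitz function $h(x)=\min\{1,4n(1-\|x\|_X)_+\}f(x)$. Restrict the integral to $t\in[r,\frac1{4n}]$ and to $x\in(1-\frac1{2n})B_X$, a set with at least half the volume of $B_X$. For such $x,t$ we have $h=f$ on $x+tB_X$ and $x+2tB_X\subseteq B_X$. Hence for some such $x,t$ and some affine $\Lambda$,
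$$\fint_{x+tB_X}\|f-\Lambda\|_Y^q\le\frac{(Cn^{3/2}\mathfrak m_q(Y)t)^q}{\log(1/(4nr))}.$$
If $\log(1/(4nr))=(C'n^{11/4}\mathfrak m_q(Y)/\e)^qK^n$ with $C'$ large, then Lemma~\ref{lem:avg} applies after rescaling $x+2tB_X$ to $B_X$. It gives the required ball, of radius at least $2r/3$.\qed

\section{A mapping that is rough at many scales}

Call a ball of radius $r$ \emph{$\e$-rough} for $f$ if it carries finitely supported probability measures $\mu_+,\mu_-$ with the same barycenter and $\|\int f\,d\mu_+-\int f\,d\mu_-\|\ge2\e r$. Affine maps have equal integrals against $\mu_+$ and $\mu_-$, so on such a ball $f$ is at uniform distance at least $\e r$ from every affine map.

\begin{theorem}\label{thm:rough}
For $n,\e$ as in Theorem~\ref{thm:upper}, there is a $1$-Lipschitz map $f$ from $\R^n$ to a finite dimensional Hilbert space for which every ball in $B^n$ of radius at least $\exp(-\e^{-n}e^{-n^{1-c_0}})$ is $(1+\frac1n)\e$-rough.
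\end{theorem}

The map is built in layers, one for each scale $t$. A layer adds cones of height and radius about $\e t$, whose tips meet every ball of radius $t$. They fill a fraction $\e^{n-o(n)}$ of space.

Some points lie in cones of very many layers. To keep the derivative bounded there, each layer precomposes the existing map with a slight contraction near the new cones. The compensating expansion is spread thinly, and it raises a potential function of the derivative by only $\e^{n-o(n)}$. This allows $\e^{-n+o(n)}$ layers.

Cones of slope nearly $1$ at comparable scales cannot simply be superposed, so we keep them disjoint. In exchange, each cone carries spirals that make the smaller balls near it rough. The larger spirals are confined to a sparse set of rays, along which the cone is less steep.

\subsection{Proof of Theorem~\ref{thm:upper} assuming Theorem~\ref{thm:rough}}

By Dvoretzky's theorem~\cite{MS}, there is a linear map $T$ from the target of $f$ to $Y$ with $|y|\le\|Ty\|_Y\le(1+\frac1{2n})|y|$. The balls in Theorem~\ref{thm:rough} remain $(1+\frac1n)\e$-rough for $T\circ f$, and $\|T\circ f\|_\Lip<1+\frac1n$.\qed

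\section{Preliminaries on the building blocks}

Let $\alpha>0$ be a small universal constant, let $c_0=\alpha/2$, and let $n$ be large. Put
\begin{gather*}
\eta=n^{-\alpha},\quad m=\lceil\eta^4n\rceil,\quad J=\lceil\eta^{-7}\rceil,\quad L=e^{\eta^{-5}},\quad\kappa=n^{-1/4},\quad\sigma=n^{-9/20},\\
\delta=e^{-n/\eta},\qquad\theta=\e^ne^{25\eta n},\qquad N=\lfloor\e^{-n}e^{-26\eta n}\rfloor .
\end{gather*}
Since $\log(1/\e)\le\eta^{-1/2}$, we have $N\delta\le n^{-2}$, and each of $n$, $1/\e$, $\theta^{-1/m}$ is $L^{o(1)}$. All $o(\cdot)$ terms refer to $n\to\infty$ and are uniform in everything else. We write $a\preceq b$ if $a\le\eta^{-C}b$ for a universal $C$ that does not depend on $\alpha$. Only finitely many such $C$ occur, and $\alpha$ is chosen last so that all these factors are at most $n^{1/100}$.

For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. For positive definite $H$ put
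$$|\xi|_H=|H^{1/2}\xi|,\qquad\|M\|_H=\|H^{-1/2}MH^{-1/2}\|,\qquad\|M\|_{2,H}=\|H^{-1/2}MH^{-1/2}\|_2.$$
If $H\le CH'$ then $\|M\|_{H'}\le C\|M\|_H$, and likewise for $\|\cdot\|_{2,H}$. The orthogonal projection onto a subspace $E$ is $\Pi_E$. A tilde denotes convolution with a fixed smooth probability density that is supported in $\kappa B^n$ and whose gradient has $L_1$ norm $n^{O(1)}$.

\subsection{Spikes}

Fix a subspace $E\subseteq\R^n$ with $\dim E\le2\eta^2n$. Write $z=w+y$ with $w\in E^\perp$ and $y\in E$.

\begin{lemma}\label{lem:porous}
There is a closed cone in $E^\perp$ whose distance function $d$ has the following properties. It vanishes on all but a fraction $2^{-n}$ of the unit sphere of $E^\perp$. If $|w|\le2$ and $\kappa\le r\le1$, then some $w'\in E^\perp$ satisfies $|w'-w|\le r$ and $d(w')\ge r/800$.
\end{lemma}

\begin{proof}
For each dyadic $a\in[\kappa/10,1]$ take a maximal $a$-separated subset of the sphere, and delete the open caps of chordal radius $a/100$ around its points. Take the cone over what remains. With $n'=\dim E^\perp$, the measure of a cap of radius $r$ is proportional to $\int_0^ru^{n'-2}(1-u^2/4)^{(n'-3)/2}du$. The concentric caps of radius $a/2$ are disjoint, so each of the $O(\log n)$ values of $a$ deletes a fraction at most $10^{-n}$.

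Given $w$ and $r$, move $w$ radially outward by $r/2$ to a point $w_1$. Choose $a$ with $r/4<a|w_1|\le r/2$, and a net point $u$ within $a$ of $w_1/|w_1|$. Since $d(u)\ge a/200$, the point $w'=|w_1|u$ works.
\end{proof}

Put $\nu(w)=|w|-d(w)/10$ and $|z|_*^2=|w|^2+|y|^2/4$, and define
$$\Omega(z)=\min\{1,4-|y|\}-\nu(w),\quad\Gamma(z)=\min\Big\{\frac{d(w)}{20},\Omega(z)\Big\},\quad\psi(z)=\Big(1-|z|_*+\frac{d(w)^2}{20|z|_*}\Big)_+,$$
with $\psi(0)=1$. The functions $\Omega$ and $\Gamma$ are $\frac32$-Lipschitz. Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta=0$ on $(-\infty,1]$, $\zeta=1$ on $[2,\infty)$ and $|\zeta'|\le2$. Call $l\in\{1,\dots,J\}$ \emph{coarse} if $2^{-l}\ge\kappa/\eta$ and \emph{fine} otherwise. Put $\zeta_l=\zeta(2^l\tilde\Gamma)$ for coarse $l$ and $\zeta_l=\zeta(3+\tilde\Omega/\eta)$ for fine $l$.

Given a sign and orthonormal $e_1,\dots,e_J\in E$, the corresponding \emph{spike} is
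$$\Psi(z)=\Big(\pm(1-\eta)\tilde\psi(z),\ \Big(\frac{2^{-l}}{10}\zeta_l(z)\,e^{\mathrm i2^l\langle e_l,z\rangle}\Big)_{l=1}^J\Big)\in\R\times\mathbb C^J .$$
Its \emph{core} is $\{\Omega\ge-2\kappa\}$ and its \emph{zone} is $\{\Omega\ge-3\kappa\}$.

\begin{lemma}\label{lem:spike}
$\Psi$ is supported in $\{\Omega\ge-3\eta\}\subseteq5B^n$, and
$$D\Psi^{T}D\Psi=P'+\frac1{100}\sum_{l}\zeta_l^2\,e_l\otimes e_l+P''.$$
Here $0\le P'\le(1-\eta)^2(I-\frac34\Pi_E)$, $P'$ vanishes outside the core, and $\|P''\|\preceq\kappa^2$. The derivative of $D\Psi^TD\Psi$ has norm $n^{O(1)}$.
\end{lemma}

\begin{proof}
If $\psi(z)>0$ then $|z|_*<1+d/20$. Hence $|y|<3$ and $\Omega(z)>d/20$, so $\Gamma=d/20$ near $z$. Let $\xi_1,\xi_2$ be the lengths of the components of a vector $\xi$ parallel and orthogonal to $z$, both with respect to $|\cdot|_*$. Put $\beta=d/|z|_*\le1$. Since $d$ is $1$-homogeneous and $1$-Lipschitz, at points of differentiability
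$$|\partial_\xi d|\le\beta\xi_1+\xi_2,\qquad|\partial_\xi\psi|\le\Big(1-\frac{\beta^2}{20}\Big)\xi_1+\frac\beta{10}\xi_2 .$$
By Cauchy--Schwarz, $|\partial_\xi\psi|^2\le(1-\beta^2/20)\xi_1^2+\xi_2^2/5$. It follows that
\begin{equation}\label{eq:joint}
|\partial_\xi\psi|^2+\tfrac19|\partial_\xi\Gamma|^2\le|\xi|_*^2 .
\end{equation}
This also holds almost everywhere on $\{\psi=0\}$, because $|\xi|\le2|\xi|_*$. By convexity it passes to $\tilde\psi,\tilde\Gamma$.

The $l$-th complex coordinate contributes $\frac1{100}(\zeta_l^2e_l\otimes e_l+4^{-l}\nabla\zeta_l\otimes\nabla\zeta_l)$ to $D\Psi^TD\Psi$. Let $P''$ be the sum of the gradient terms for fine $l$. Let $P'$ be the sum of those for coarse $l$ and the contribution of the first coordinate. At each point at most one coarse $l$ has $\nabla\zeta_l\ne0$, and its term is at most $\frac1{25}\nabla\tilde\Gamma\otimes\nabla\tilde\Gamma$. So~\eqref{eq:joint} bounds $P'$. The claims on supports hold because $\Omega>0$ wherever $\psi>0$ or $\Gamma>0$. Finally, the first two derivatives of $\tilde\psi$ and of all $\zeta_l$ are $n^{O(1)}$.
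\end{proof}

The next lemma says that if a typical point of a ball is close to the zone, then a spiral of matching scale has full amplitude somewhere in the ball.

\begin{lemma}\label{lem:plateau}
Let $z_0=w_0+y_0$ and $2^{-J/2}\le\tau\le2000$, and define $l$ by $10^{-8}\tau\le2^{-l}<2\cdot10^{-8}\tau$. Suppose that $z_0+\xi$ is within $20\e\tau$ of the zone for some $\xi$ with
\begin{equation}\label{eq:typical}
\tau/4\le|\xi|\le2\tau,\qquad|\Pi_{E+\R w_0}\xi|\le\tau/1000 .
\end{equation}
Then there is $w\in E^\perp$ with $|w|\le0.85\tau$ such that $\zeta_l=1$ on the ball of radius $10\cdot2^{-l}+\kappa$ around $z_0+w$.
\end{lemma}

\begin{proof}
If $l$ is fine then $\tau=o(\eta)$, and $w=0$ works. If $l$ is coarse then $\kappa\le\eta\tau$, so $\Omega(z_0+\xi)\ge-\tau/1000$. With $w'=w_0+\Pi_{E^\perp}\xi$ we get $\Omega(w'+y_0)\ge-\tau/500$.

Let $w_1$ be the point closest to $0$ with $|w_1-w_0|\le0.8\tau$. If $w_1=0$, then~\eqref{eq:typical} gives $\nu(w')-\nu(w_1)\ge0.9|w'|\ge0.22\tau$. Otherwise $|w'|-|w_1|\ge0.799\tau$ and $|w'-w_1|\le2.8\tau$, so $\nu(w')-\nu(w_1)\ge0.5\tau$. In both cases $\Omega(w_1+y_0)\ge\tau/5$. In particular $\tau\le5$ and $|w_1|\le2$.

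Lemma~\ref{lem:porous} with $r=\tau/20$ gives $w_2$ within $\tau/20$ of $w_1$ with $d(w_2)\ge\tau/16000$. Then $\Gamma(w_2+y_0)\ge\tau/320000\ge100\cdot2^{-l}$. Since $\kappa\le2^{-l}$, we can take $w=w_2-w_0$.
\end{proof}

\subsection{A contracting vector field}

Fix also an $m$-dimensional subspace $F\subseteq E$, and put $z_F=\Pi_Fz$. Let $\omega$ be the mollification of $\eta^{-1}\max\{\nu(w)-1-4\eta,\,|y-z_F|-5\}$; it does not depend on $z_F$. Define
$$\Theta=1+\frac{|z_F|^2}m,\qquad g=\Theta^{-m/2}\exp(-\omega_+^J),\qquad T=\{g\ge\theta/2\},\qquad p=\mathbf 1_T\,\frac g\Theta .$$
We call $T$ the \emph{tail}, and we write $T^+$ for its $\eta$-neighborhood. Smoothing $(u-\theta)_+$ gives a function $\varphi$ with $\varphi=0$ on $[0,\theta/2]$, $(u-\theta)_+\le\varphi(u)\le u$, $0\le\varphi'\le1$ and $u|\varphi''(u)|\lesssim1$. Put $V(z)=-\varphi(g(z))z_F/m$.

\begin{lemma}\label{lem:field}
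The field $V$ is $C^2$ and supported in $T$, and
$$\operatorname{div}V\le\theta-p,\qquad|V|+\|DV\|\preceq\sqrt p/n,\qquad\|DV\|+\|D^2V\|\le L^{o(1)}p .$$
Moreover, $p\gtrsim1$ on the support of $\Psi$, $T^+\subseteq L^{o(1)}B^n$, and $\vol(T^+)\le e^{10\eta n}\vol(B^n)/\theta$.
\end{lemma}

\begin{proof}
On $T$ we have $\operatorname{div}V=-\varphi(g)+\varphi'(g)g(1-1/\Theta)\le\theta-g/\Theta$. Differentiation also gives $|V|+\|DV\|\preceq g(1+|z_F|^2)(1+\omega_+^J)/n$. This is $\lesssim\sqrt p/n$, because $g/\sqrt p=\Theta^{-(m-2)/4}\exp(-\omega_+^J/2)$. On $T$ we have $\Theta\le(2/\theta)^{2/m}=L^{o(1)}$ and $\omega_+^J\le n^2$. So the first two derivatives of $\log g$ are $L^{o(1)}$ there, which gives the third estimate. On the support of $\Psi$ we have $\omega\le0$ and $|z_F|\le5$, so $p\gtrsim1$.

Since $\omega\le2$ on $T$, the points of $T^+$ satisfy $\nu(w)\le1+9\eta$, $|y-z_F|\le6$ and $|z_F|\le2\sqrt m(2/\theta)^{1/m}$. The radial function of $\{\nu\le1\}$ is at most $10/9$, and it equals $1$ outside a fraction $2^{-n}$ of the directions. So this set has at most twice the volume of the unit ball of $E^\perp$. Hence $\vol(T^+)\le(1+9\eta)^nn^{O(\dim E)}\vol(B^n)/\theta$.
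\end{proof}

\subsection{The potential}

A \emph{state} is a pair of symmetric matrices $G\ge0$ and $H\ge\delta I$ such that $G+H=\ell I$ for some $\ell\in[1,1+n^{-2}]$. Let $\chi(u)=\sqrt n\,(u-10m)_+^2/m$. The \emph{potential} of a state is the convex function
$$\cB=-\frac\eta{\sqrt n}\log\det H-\log\det(H+e^{-\sqrt n}I)+\chi(\tr G).$$
We also attach to a state the quantities
$$W^0=\frac\eta{\sqrt n}H^{-1}+(H+e^{-\sqrt n}I)^{-1},\qquad W=W^0+\chi'(\tr G)I,\qquad b=1+\chi'(\tr G).$$
Then $\frac b2I\le W\le2bH^{-1}$. A state is \emph{rich} if $G$ has at least $m$ eigenvalues that are at least $m/n$, and \emph{poor} otherwise.

\begin{lemma}\label{lem:state}
A poor state has $\tr G\le3m$ and $\cB\le3m\sqrt n$. If $\cB\le4m\sqrt n$, then $b\le7\sqrt n$ and at most $14\eta^3n$ eigenvalues of $G$ exceed $\eta$. If in addition the state is rich, then some $m$ eigenvectors span a subspace $F$ on which
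\begin{equation}\label{eq:F}
G\ge\frac mnI\qquad\text{and}\qquad W^0H\ge\frac{\eta b}{\sqrt n}I .
\end{equation}
\end{lemma}

\begin{proof}
An eigenvalue of $G$ contributes between $-1/n$ and $2\sqrt n$ to the logarithmic terms, and at most $4m/n$ if it is less than $m/n$. This gives the first claim. If $\cB\le4m\sqrt n$ then $\chi(\tr G)\le4m\sqrt n+1$, so $\tr G\le13m$. This gives the second claim.

If $b=1$, the second condition in~\eqref{eq:F} holds on all of $\R^n$. If $b>1$ then $\tr G>10m$, so at least $8m$ eigenvalues of $G$ are at least $m/n$. An eigenvalue of $H$ below $e^{-\sqrt n}$ contributes at least $\sqrt n-1$ to $\cB$, so there are at most $5m$ of these. On the remaining eigenvectors $W^0H\ge1/2\ge\eta b/\sqrt n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rough}}

\subsection{The inductive scheme}

Put $t_k=(1+\eta)^{-k}$ and $\rho_k=(1+10\eta)\e t_k$. Starting from $f_0=0$, we define for $k=1,\dots,N$
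$$f_k=(f_{k-1}\circ\phi_k,\Psi_k),\qquad\phi_k=\mathrm{id}+u_k,\qquad G_k=Df_k^TDf_k,\qquad H_k=(1+k\delta)I-G_k .$$
For $k\le0$ put $G_k=0$, $H_k=I$ and $\phi_k=\mathrm{id}$. A \emph{trajectory} is a sequence of points with $x_{i-1}=\phi_i(x_i)$. Along a trajectory, every object with index $i$ is evaluated at $x_i$. Thus $G_i-G_{i-1}=X_i+P_i$, where
\begin{equation}\label{eq:rec}
X_i=G_{i-1}Du_i+Du_i^TG_{i-1}+Du_i^TG_{i-1}Du_i,\qquad P_i=D\Psi_i^TD\Psi_i .
\end{equation}

\emph{Backgrounds.} Layer $k$ is adapted to the state $J$ steps earlier, which is nearly constant at scale $t_k$. The \emph{background} $(\bG_k(x),\bH_k(x))$ is the state $(G_{k-J},H_{k-J})$ along the trajectory with $x_{k-1}=x$. While discussing layer $k$ we write $|\xi|_x=|\xi|_{\bH_k(x)}$.

Fix once and for all a subspace $\mathcal C\subseteq\R^n$ of dimension $\lceil\eta^2n\rceil$. To each $a\in\R^n$ attach the following data, in a Borel way.
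\begin{itemize}
\item The \emph{low space} $\mathcal L$, spanned by the eigenvectors of $\bG_k(a)$ with eigenvalue at most $\eta$.
\item An $m$-dimensional subspace $F$, which satisfies~\eqref{eq:F} if the background at $a$ is rich.
\item The subspace $E=\mathcal L^\perp+F+\bH_k(a)^{-1/2}\mathcal C$, and a cone in $E^\perp$ as in Lemma~\ref{lem:porous}.
\end{itemize}
Lemma~\ref{lem:state} and (I4) below show that $F$ exists and that $\dim E\le2\eta^2n$.

\emph{Sites.} A \emph{site} $s$ consists of an anchor $a$, a center $c$ with $|c-a|_a\le L^2t_k$, and a sign. It inherits the data and the background of its anchor; we write $\bG_s,\bH_s,\bW_s,\bar b_s$ accordingly. Put
$$z_s(x)=\bH_s^{1/2}(x-c)/\rho_k,\qquad B_s=\{|z_s|\le6\},\qquad p_s=p\circ z_s .$$
The core, zone and tail of $s$ are the preimages under $z_s$ of the sets with these names.

Layer $k$ is a finite set $S_k$ of sites with the following properties.
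\begin{enumerate}
\item[(S1)] The centers of distinct sites satisfy $|c-c'|_c>t_k/4$.
\item[(S2)] Each $B_s$ is disjoint from the zones of all layers $j$ with $k-J<j<k$.
\item[(S3)] No point lies in more than $J$ tails of $S_k$.
\item[(S4)] For every $x\in B^n$ one of the following holds.
\begin{enumerate}
\item[(a)] There are finite sets $U_\pm\subseteq x+t_kB^n$ whose convex hulls intersect, and each point of $U_\pm$ satisfies $|z_s|\le\eta$ for some $s\in S_k$ of sign $\pm$.
\item[(b)] There are $s\in S_j$ with $k-J<j<k$, an index $l$ with $10^{-8}t_k\le2^{-l}\rho_j<2\cdot10^{-8}t_k$, and $x^*\in x+0.9t_kB^n$, such that $\zeta_l=1$ on the ball of radius $9\cdot2^{-l}+\kappa$ around $z_s(x^*)$.
\end{enumerate}
\end{enumerate}

\emph{The maps.} A \emph{parent} of $s\in S_k$ is a site $s'\in S_j$ with $k-J<j<k$ and $B_s\cap B_{s'}\ne\emptyset$. We shall see that $s$ has at most $J$ parents. Since $\dim(\mathcal L\cap\bH_s^{-1/2}\mathcal C)\ge2J^2$, we can choose orthonormal $e_1,\dots,e_J$ in this intersection subject to the following rule. Call $v_l=\bH_s^{1/2}e_l\in\mathcal C$ the \emph{covectors} of $s$, and put $\xi_l=\bH_s^{-1/2}e_l$, so that $|\xi_l|\le2$. We require that
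\begin{equation}\label{eq:orth}
\langle\xi_l,v'\rangle=0\quad\text{for every covector $v'$ of every parent of $s$.}
\end{equation}
Let $\Psi_k$ be the sum over $s\in S_k$ of the resulting spikes $\rho_k\Psi\circ z_s$. Their supports are disjoint by (S1). Let $u_k$ be the sum, over the sites of $S_k$ with rich background, of
$$u_s=\rho_k\bH_s^{1/2}K_s\,V\circ z_s,\qquad\text{where}\quad K_s=n^{1/20}\,\bar b_s\big((\bG_s\bW_s\bH_s)|_F\big)^{-1}.$$
By~\eqref{eq:F} and $\bW_s\ge\frac12\bar b_sI$, and because these matrices commute,
\begin{equation}\label{eq:K}
Du_s=\bH_s^{1/2}K_s\,DV\,\bH_s^{1/2},\quad\|K_s\|\preceq n^{11/20},\quad\|\bH_s^{1/2}K_s\|\preceq n^{3/10},\quad\|\bH_sK_s\|\preceq n^{1/20}.
\end{equation}

\emph{The inductive claims.} A trajectory \emph{visits} layer $i$ if $x_i$ lies in the support of one of its spikes. It \emph{hits} layer $i$ if $x_i$ lies in one of its cores. Put $\pi_i=\sum_{s\in S_i}p_s(x_i)\le J$. We prove by induction on $k$ that $S_k$ exists and that along every trajectory:
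\begin{enumerate}
\item[(I1)] $|u_k|\preceq\sigma\rho_k$ and $\|Du_k\|_{H_{k-1}}\preceq\sigma\sqrt{\pi_k}$.
\item[(I2)] $H_k\ge\eta H_{k-1}+\delta I$. For $k-J\le i<k$ we have $\frac\eta2H_i\le H_k\le1.1H_i+J\delta I$, and $H_k\ge0.9H_i$ if no layer in $(i,k]$ is hit.
\item[(I3)] $\|\partial_\xi G_k\|_{H_k}\le L|\xi|_{H_k}/\rho_k$ for all $\xi\in\R^n$.
\item[(I4)] $\cB_k\le4m\sqrt n$.
\end{enumerate}
Claim (I1) will be deduced from the explicit bounds (I2)--(I4) for earlier indices, so its constants do not grow with $k$.

Assume all this for indices below $k$. We record four consequences.

First, by (I2) and $H_i\ge\delta I$, the matrices $H_i$ and $H_j$ with $|i-j|\le3J$ are interchangeable in $\preceq$ estimates. Also, by (I1), for $i\ge j-1$,
\begin{equation}\label{eq:disp}
|x_i-x_j|\preceq\sigma\rho_j,\qquad\text{and so}\qquad|z_s(x_i)-z_s(x_j)|=o(\kappa)\quad\text{for }s\in S_j.
\end{equation}
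In particular, a trajectory that hits the core of a site lies in its zone at all later indices.

Second, the background varies slowly:
\begin{equation}\label{eq:slow}
|x'-x|_x\le L^3t_k\quad\Longrightarrow\quad\|\bH_k(x')-\bH_k(x)\|_{\bH_k(x)}\le1/L .
\end{equation}
Indeed, $|Du_i\,\xi|_H\le2\|Du_i\|_H|\xi|_H$ for $H=H_{k-J}$. So by (I1) the derivative of $x_{k-1}\mapsto x_{k-J}$ has norm at most $2$ with respect to $|\cdot|_H$. By (I3), $\|\partial_\xi\bH_k(x)\|_{\bH_k(x)}\le2L|\xi|_x/\rho_{k-J}$. Since $\rho_{k-J}\ge L^6t_k$, integrating along $[x,x']$ gives~\eqref{eq:slow}.

Third, let $s\in S_j$ with $k-J<j<k$, let $x\in B_s$, and suppose that $|x-x'|_{x'}\le2L^2t_k$. Then
\begin{equation}\label{eq:dist}
0.8\,\bH_s\le\bH_k(x')\le1.2\,(\bH_s+J\delta I).
\end{equation}
To see this, take the trajectory with $x_{k-1}=x$. By~\eqref{eq:disp} and (S2) it hits no layer in $(j-J,j)$. So (I2) gives $0.9H_{j-J}\le H_{k-J}\le1.1H_{j-J}+J\delta I$. Now apply~\eqref{eq:slow} in layers $j$ and $k$.

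Fourth, a site $s$ of layer $k$ has at most one parent in each layer $j$. Indeed, by~\eqref{eq:dist} the ball $B_s$ has diameter at most $14\rho_j$ in the norm of a parent, so two parents would violate (S1).

\subsection{Choosing the sites}

Write $t=t_k$ and $\rho=\rho_k$. Let $\mathcal N$ be a maximal set in $\R^n$ whose distinct points satisfy $|x-x'|_x>\eta\rho/8$. By~\eqref{eq:slow}, every $x'\in\R^n$ is \emph{near} some $x\in\mathcal N$, meaning that $|x'-x|_x\le\eta\rho/4$. Also, at most $L^{2n}$ points of $\mathcal N$ lie within $|\cdot|_x$-distance $Lt$ of any $x$. Let $\mathcal N_0$ be the finite set of net points that have a point of $B^n$ near them. For $x\in\mathcal N_0$, let $\Pi$ be the projection onto the low space at $x$, and put
$$C_x=x+\bH_k(x)^{-1/2}A_xB^n,\qquad A_x=(1-\eta)t\,\Pi+\frac{\eta\rho}4(I-\Pi).$$
By Lemma~\ref{lem:state}, $\det A_x\ge e^{-2\eta n}t^n$. Call a point $c$ \emph{blocked} if a zone of some layer in $(k-J,k)$ contains a point $c'$ with $|c'-c|_c\le7\rho$.

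\begin{lemma}\label{lem:blocked}
If more than half of $C_x$ is blocked, then {\rm(S4)(b)} holds at every $x'$ near $x$.
\end{lemma}

\begin{proof}
Let $s\in S_j$ block a point of $C_x$, and put $\tau=t/\rho_j$. Then~\eqref{eq:dist} holds at $x$. Since $\bH_s\ge\delta I$ and all but $14\eta^3n$ of its eigenvalues are at least $1-\eta$, it gives $\det\bH_k(x)\le2^n\det\bH_s$. Hence
$$z_s(C_x)=z_0+MB^n,\qquad z_0=z_s(x),\quad\|M\|\le2\tau,\quad|\det M|\ge(\tau/2)^n .$$
The points blocked by $s$ are mapped by $z_s$ to within $8\rho/\rho_j\le\min\{8,20\e\tau\}$ of the zone. In the norm $|\cdot|_{\bH_j(x)}$, the centers of all such $s\in S_j$ lie within $6\rho_j+3t$ of $x$ and are $t_j/5$-separated.

If $\tau>2000$, there are thus at most $33^n$ such sites, and each blocks a fraction at most $(26/\tau)^n$ of $C_x$. Together they block a fraction at most $2^{-n}$.

If $\tau\le2000$, there is only one such site, because $\rho_j\le2\e t_j$. A uniformly random $\xi\in MB^n$ satisfies~\eqref{eq:typical} except with probability $e^{-cn}$, for a universal $c>0$. Indeed, $|\xi|<\tau/4$ has probability at most $2^{-n}$. The second condition follows from concentration of measure on $B^n$~\cite{MS}, since $\Pi_{E+\R w_0}M$ has rank $o(n)$ and norm at most $2\tau$.

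There are fewer than $J$ layers to consider. So Lemma~\ref{lem:plateau} applies to some $s$, and gives a vector $w\in E^\perp\subseteq\mathcal L$. Take $x^*=x'+\rho_j\bH_s^{-1/2}w$. Then $|x^*-x'|<0.9t$, and $z_s(x^*)$ is within $\eta\tau\le2^{-l}$ of $z_0+w$.
\end{proof}

Now take a Poisson process of sites with centers in $\bigcup_{x\in\mathcal N_0}C_x$, with independent fair signs, and with intensity
$$\frac{e^{3\eta n}\det\bH_k(a)}{\vol(tB^n)\vol(L^2tB^n)}\,da\,dc\qquad\text{on }\{|c-a|_a\le L^2t\}.$$
By~\eqref{eq:slow}, the centers have intensity $(1+o(1))e^{3\eta n}\sqrt{\det\bH_k(c)}/\vol(tB^n)$. Call two sites \emph{neighbors} if they violate (S1) in either order. The neighbors of a given site have total intensity at most $3^{-n}$. Let $S_k$ consist of the sites that have no neighbor and whose center is not blocked. Then (S1) and (S2) hold. We consider two kinds of bad events.

For $x\in\mathcal N$, let $\mathcal E_x$ be the event that $z_s(x)\in T^+$ for at least $J$ sites. Integrating first in $c$ and using Lemma~\ref{lem:field}, we see that these sites have total intensity at most
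$$2e^{3\eta n}(\rho/t)^ne^{10\eta n}/\theta\le e^{-\eta n}.$$
So $\mathcal E_x$ has probability at most $e^{-\eta nJ}\le e^{-n/\eta^6}$.

For $x\in\mathcal N_0$ such that at most half of $C_x$ is blocked, let $\mathcal E'_x$ be the event that the positive and the negative centers of $S_k$ in $C_x$ have disjoint convex hulls. We bound its probability in three steps.
\begin{itemize}
\item The number of unblocked centers in $C_x$ is Poisson with mean at least $e^{\eta n}/3$. It is less than $2n^3$ with probability at most $e^{-n^2}$.
\item Suppose that $2n$ sites centered in $C_x$ have neighbors. Then we can build a list in $n$ rounds, each time appending one of these sites that is not yet listed, together with a neighbor if it has no listed neighbor. By the multivariate Mecke formula~\cite{LP}, the expected number of lists of this form is at most $(2n3^{-n}+2e^{3\eta n}3^{-n})^n\le e^{-n^2}$.
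\item Outside these two events, $S_k$ has $n^3$ centers in $C_x$. By the Sauer--Shelah lemma~\cite{AS}, hyperplanes separate at most $(n^3+1)^{n+1}$ of their $2^{n^3}$ sign patterns.
\end{itemize}
So $\mathcal E_x'$ has probability at most $3e^{-n^2}$.

Only finitely many of these events are nonempty. Both $\mathcal E_x$ and $\mathcal E'_x$ depend only on the sites with $|c-x|_x\le Lt/4$. So each event is mutually independent of all but at most $2L^{2n}=2e^{2n/\eta^5}$ of the others. By the Lov\'asz local lemma~\cite{AS}, some realization avoids them all.

For this realization (S3) holds, since if $x'$ is near $x$ and lies in the tail of $s$, then $z_s(x)\in T^+$. To check (S4), let $x'\in B^n$ be near $x$. By Lemma~\ref{lem:blocked} we may assume that at most half of $C_x$ is blocked. Let $U_\pm$ be the images of the centers in $C_x$ of sign $\pm$ under the affine map $c\mapsto x'+\Pi(c-x)$. This map sends $C_x$ into $x'+tB^n$ and moves its points by at most $\eta\rho/2$ in $|\cdot|_x$. So (S4)(a) holds at $x'$.

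\subsection{Proof of (I1), (I2) and (I3)}

The bound on $|u_k|$ follows from~\eqref{eq:K}, Lemma~\ref{lem:field} and (S3). So by~\eqref{eq:slow}, for $j\le k$,
\begin{equation}\label{eq:anchor}
x_j\text{ lies in the tail of }s\in S_j\quad\Longrightarrow\quad\|H_{j-J}-\bH_s\|_{\bH_s}\le1/L .
\end{equation}
Since $\|Du_s\|_{\bH_s}\preceq\sigma\sqrt{p_s}$, this proves (I1).

For a visited layer $j$, let $Q_j=\sum_lv_l\otimes v_l$, summed over the covectors of the visited site. Put $Q_j=0$ for other layers. Since $G_{j-1}$ commutes with $H_{j-1}$, (I1) gives $\|X_j\|_{H_{j-1}}\preceq\sigma\sqrt{\pi_j}$. By Lemma~\ref{lem:spike}, for $1\le j\le k$,
\begin{equation}\label{eq:step}
H_j=H_{j-1}+\delta I-P_j'-Q_j'+\mathcal R_j,\qquad\|\mathcal R_j\|_{H_{j-1}}\preceq\sigma .
\end{equation}
Here $P'_j=0$ unless layer $j$ is hit, and $Q_j'=\frac1{100}\sum_l\zeta_l^2v_l\otimes v_l\le Q_j/100$. We claim that
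\begin{equation}\label{eq:Q}
\sum_{i<j\le k}Q_j\le2H_i\qquad(k-J\le i<k).
\end{equation}

Let $v$ be a covector of a site $s$ visited in layer $j\in(i,k]$, and let $\xi=\bH_s^{-1}v$. By (S2), no layer in $(j-J,j)$ is hit. By~\eqref{eq:disp}, every site visited in those layers is a parent of $s$. So~\eqref{eq:orth} gives $P'_h\xi=Q'_h\xi=0$ for $j-J<h<j$. Apply~\eqref{eq:step} to $\xi$ and sum over the layers in $(j-J,i]$. Using~\eqref{eq:anchor} and $\delta|H_i^{-1/2}\xi|\le2\sqrt\delta$, we obtain
$$|H_i^{-1/2}(H_i\xi-v)|\preceq\sigma .$$
Let $v'$ be a covector of a site visited in a layer in $(i,j]$. Then $|H_i^{-1/2}v'|\preceq1$, so $|\langle H_i^{-1}v,v'\rangle-\langle\xi,v'\rangle|\preceq\sigma$. The product $\langle\xi,v'\rangle$ is $1$ if $v'=v$ and $0$ otherwise. Thus the Gram matrix of the at most $J^2$ vectors $H_i^{-1/2}v$ has norm $1+o(1)$. This proves~\eqref{eq:Q}.

Summing~\eqref{eq:step} gives the upper bound in (I2). Together with~\eqref{eq:Q} it also gives $H_k\ge0.9H_i+\delta I$ if no layer in $(i,k]$ is hit.

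Suppose that layer $k$ is hit, at the site $s$. Then no layer in $(k-J,k)$ is hit. Express all forms in the coordinates of $s$, that is, conjugate them by $\bH_s^{-1/2}$. All covectors lie in $\mathcal C$, and $\bH_s^{-1/2}\mathcal C\subseteq E$. So~\eqref{eq:Q} and~\eqref{eq:anchor} give $\sum_{k-J<j\le k}Q_j\le3\Pi_E$. By~\eqref{eq:step} and Lemma~\ref{lem:spike},
\begin{align*}
H_{k-1}&\ge(1-o(\eta))I-0.03\,\Pi_E,\\
P_k'+Q_k'-\mathcal R_k&\le(1-\eta)^2\big(I-\tfrac34\Pi_E\big)+0.03\,\Pi_E+o(\eta)I\le(1-\eta)H_{k-1}.
\end{align*}
Hence $H_k\ge\eta H_{k-1}+\delta I$ in the original coordinates. Finally, at most one layer $j\in(i,k]$ is hit, and in that case $H_k\ge0.9H_j\ge0.9\eta H_{j-1}\ge0.81\eta H_i$. This proves (I2).

For (I3), fix $H=H_k$ and let $a_j$ be the norm of the trilinear form $DG_j(x_j)$ with respect to $|\cdot|_H$. Differentiate the identity $G_j=D\phi_j^T(G_{j-1}\circ\phi_j)D\phi_j+P_j$ for $k-J<j\le k$. The norm of $D\phi_j$ is $1+o(1/J)$. The derivative of $P_j$ has norm $L^{o(1)}/\rho_j$ by Lemma~\ref{lem:spike}. The terms containing $D^2u_j$ also have norm $L^{o(1)}/\rho_j$, because
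$$|H^{-1/2}D^2u_j(\xi,\xi')|\le L^{o(1)}|\xi|_H|\xi'|_H/\rho_j\qquad\text{and}\qquad|G_{j-1}\xi|_H\preceq|\xi|_H .$$
So $a_j\le(1+o(1/J))a_{j-1}+L^{o(1)}/\rho_j$. Since $a_{k-J}\preceq L/\rho_{k-J}$, we get $a_k\le L/\rho_k$.

\subsection{Proof of (I4)}

Fix a trajectory, and let $1\le j\le k$. The form $P_j$ has rank at most $2J+1$ and satisfies $\|P_j\|_{H_j}\preceq1$, and it vanishes unless $\pi_j\gtrsim1$. By~\eqref{eq:K} and $\|DV\|_2\preceq\sqrt{p/n}$,
\begin{equation}\label{eq:second}
\tr(H_j^{-1}P_j)\preceq\pi_j,\qquad\|Du_jH_j^{-1/2}\|_2^2\preceq n^{-2/5}\pi_j .
\end{equation}
Next, $\tr(G_{j-1}Du_s)=\tr\big((\bH_s^{1/2}G_{j-1}\bH_s^{-1/2})(\bH_sK_s)DV\big)$. The first factor has norm $\preceq1$, because $G_{j-1}$ commutes with $H_{j-1}$. So this trace is $\preceq n^{1/20}\sqrt{p_s}$ in absolute value. Together with (I1) and~\eqref{eq:second} this gives
\begin{equation}\label{eq:incr}
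\|G_j-G_{j-1}\|_{2,H_j}+|\tr G_j-\tr G_{j-1}|\preceq n^{1/20}\sqrt{\pi_j}.
\end{equation}
The Lipschitz constant of $\chi'$ is $\preceq n^{-1/2}$, so $b_j$ changes by $o(1)$ over $J$ steps.

Let $i\le k$, and let $x_i$ lie in the tail of $s\in S_i$. We drop the subscript $s$ from the background. Put $\Xi=n^{1/20}\sum_{i-J<j\le i}\sqrt{\pi_j}+n/L$. By~\eqref{eq:anchor} and~\eqref{eq:incr}, for $G\in\{G_{i-1},G_i\}$,
\begin{equation}\label{eq:delay}
\|G-\bG\|_{2,\bH}+|\tr G-\tr\bG|+\sqrt n\,|b_i-\bar b|\preceq\Xi .
\end{equation}
Call $i$ \emph{exceptional} if $i=0$ or if some such $s$ has a poor background. In the latter case $\tr G_i\le10m$ by~\eqref{eq:delay}, and $H_i\ge\frac\eta3\bH$. So by Lemma~\ref{lem:state}, every exceptional $i$ satisfies
\begin{equation}\label{eq:exc}
\cB_i\le3m\sqrt n+O(n\log n).
\end{equation}

Now suppose that $i$ is not exceptional, and put $\Delta_i=\delta\tr W_i^0$. Convexity bounds $\cB_i-\cB_{i-1}$ by the derivative of $\cB$ at the new state. Using~\eqref{eq:rec}, \eqref{eq:second} and $W_i\le2b_iH_i^{-1}$, we get
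\begin{equation}\label{eq:convex}
\cB_i-\cB_{i-1}\le\tr\big(W_i(X_i+P_i)\big)-\Delta_i\le2\sum_s\tr(W_iG_{i-1}Du_s)+n^{1/100}b_i\pi_i-\Delta_i .
\end{equation}
The matrix $K_s$ was chosen to make each summand a divergence up to a small error. Namely,
\begin{equation}\label{eq:div}
\tr(W_iG_{i-1}Du_s)=n^{1/20}\,\bar b\,\big(\operatorname{div}V+\tr(R\,DV)\big),
\end{equation}
where
$$R=\bH^{\frac12}(W_i-\bW)\bH^{-\frac12}\bW^{-1}\Pi_F+\big(\bH^{\frac12}W_i\bH^{\frac12}\big)\big(\bH^{-\frac12}(G_{i-1}-\bG)\bH^{-\frac12}\big)\big((\bG\bW)|_F\big)^{-1}\Pi_F .$$

In the second term of $R$, the outer factors have norms $\preceq\bar b$ and $\preceq1/\bar b$. So this term has Hilbert--Schmidt norm $\preceq\Xi$ by~\eqref{eq:delay}. By the resolvent identity, the first term is the sum of $(b_i-\bar b)\bW^{-1}\Pi_F$ and of the two products
$$\big(\bH^{\frac12}(H_i+hI)^{-1}\bH^{\frac12}\big)\,\big(\bH^{-\frac12}(\bH-H_i)\bH^{-\frac12}\Pi_F\big)\,\big(\gamma(\bH+hI)^{-1}\bW^{-1}\big)$$
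with $(\gamma,h)=(\eta/\sqrt n,0)$ and $(\gamma,h)=(1,e^{-\sqrt n})$. Here the outer factors have norm $\preceq1$. The matrix $\bH-H_i$ differs from $G_i-\bG$ by a multiple of $I$ of size at most $J\delta$. By $\bH\ge\delta I$ and~\eqref{eq:F},
$$\|\delta\bH^{-1}\Pi_F\|_2^2\le\delta\tr(\bH^{-1}\Pi_F)\le\frac{\sqrt n}{\eta\bar b}\,\delta\tr\bW^0\preceq\frac{\sqrt n\,\Delta_i}{b_i}.$$
Altogether $\|R\|_2\preceq\Xi+n^{1/4}\sqrt{\Delta_i/b_i}$.

We use $\|DV\|_2\le L^{o(1)}p_s$ against the term $n/L$ of $\Xi$, and $\|DV\|_2\preceq\sqrt{p_s/n}$ against the other terms. By the arithmetic-geometric mean inequality,
$$n^{1/20}\,\bar b\,|\tr(R\,DV)|\preceq n^{-1/5}\Big(\sum_{i-J<j\le i}b_j\pi_j+\Delta_i\Big).$$
Insert this and $\operatorname{div}V\le\theta-p_s$ into~\eqref{eq:div} and~\eqref{eq:convex}. There are at most $J$ summands and $\bar b\le7\sqrt n$, so
\begin{equation}\label{eq:final}
\cB_i-\cB_{i-1}\le-b_i\pi_i+\frac1J\sum_{i-J<j\le i}b_j\pi_j+n\theta .
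\end{equation}

Let $i_0\le k$ be the last exceptional index, and sum~\eqref{eq:final} over $i_0<i\le k$. Each $b_j\pi_j$ with $j>i_0$ receives a nonpositive total coefficient. Those with $j\le i_0$ contribute $O(J^2\sqrt n)$, and $nN\theta\le1$. By~\eqref{eq:exc},
$$\cB_k\le3m\sqrt n+O(n\log n)\le4m\sqrt n .$$
This proves (I4) and completes the induction.

\subsection{Roughness}

Since $H_N>0$, the map $f_N$ is $(1+n^{-2})$-Lipschitz. Its $j$-th block of coordinates is $\Psi_j\circ\Phi_j$, where $\Phi_j=\phi_{j+1}\circ\dots\circ\phi_N$. Take a ball $x+rB^n\subseteq B^n$ with $r\ge t_N$, choose $k\in\{1,\dots,N\}$ with $t_k\le r\le t_{k-1}$, and apply (S4).

In case (a), \eqref{eq:disp} shows that $|z_s\circ\Phi_k|\le\eta+\kappa$ at each point of $U_\pm$, for a site $s$ of sign $\pm$. So the first coordinate of $\Psi_k\circ\Phi_k$ has sign $\pm$ on $U_\pm$, and its modulus there is at least $(1-3\eta)\rho_k\ge(1+\eta)\e r$. Since the convex hulls of $U_+$ and $U_-$ intersect, the ball is $(1+\eta)\e$-rough.

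In case (b), put $h=\pi2^{-l}\rho_j\xi_l$. The points $x^*$ and $x^*\pm h$ lie in the ball, and $z_s(x^*\pm h)=z_s(x^*)\pm\pi2^{-l}e_l$. By~\eqref{eq:disp}, $\zeta_l\circ z_s\circ\Phi_j=1$ at all three points. Moreover, $\Phi_j-\mathrm{id}$ oscillates by $o(t_k)$ on the ball. This is because $|\Phi_k-\mathrm{id}|\preceq\sigma\rho_k$, and $\|Du_i\|\preceq\sigma$ for the fewer than $J$ indices $i\in(j,k]$. So if $\lambda$ is the value of the $l$-th complex coordinate of $\Psi_j\circ\Phi_j$ at $x^*$, then its values at $x^*\pm h$ are $-(1+o(1))\lambda$. Here $|\lambda|=2^{-l}\rho_j/10\ge10^{-9}t_k\ge10\e t_k$. Again the ball is $(1+\eta)\e$-rough.

Finally, $\log(1/t_N)\ge\eta N/2\ge\e^{-n}e^{-n^{1-c_0}}$. Hence $f=f_N/(1+n^{-2})$ proves Theorem~\ref{thm:rough}.\qed

\end{document}
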